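# Compatible systems of mod $p$ Galois representations: sparse sets of primes, and dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khare proved that one-dimensional compatible systems of mod $p$ Galois representations arise from Hecke characters, and conjectured that all integral compatible systems are motivic. We show that his theorem, over a number field of degree $d$, needs only $x^{d/(d+1)+\epsilon}$ of the primes $p\le x$. We then prove his conjecture for odd two-dimensional systems over $\mathbf Q$ whose Frobenius traces $a_r$ have size $\exp(o(\sqrt r))$. No hypothesis is made on conductors, on Serre weights, or on the behaviour at $p$.

## 1. Introduction

Let $K,L$ be number fields, $S$ a finite set of primes of $K$, and $\Lambda$ an infinite set of primes of $L$. The residue characteristic of $\lambda\in\Lambda$ is always written $p$. Let $\pi_\Lambda(x)$ count the primes $p\le x$ that occur. We say that $\Lambda$ has *positive lower density* if $\pi_\Lambda(x)\gg x/\log x$ for large $x$.

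A *compatible system on $\Lambda$* consists of continuous semisimple representations $\rho_\lambda:G_K\to GL_n(\mathbf F_\lambda)$, for $\lambda\in\Lambda$, and monic polynomials $f_r\in L[T]$, for primes $r\notin S$. Whenever $r\notin S$ and $r\nmid p$, we require that:

- $\rho_\lambda$ is unramified at $r$;
- if $f_r$ is $\lambda$-integral, its reduction is the characteristic polynomial of $\rho_\lambda(\mathrm{Frob}_r)$.

The system is *integral* if all $f_r$ lie in $\mathcal O_L[T]$. When $\Lambda$ omits only finitely many primes, this is Khare's definition [K1].

### Previous results

The main theorem of [K1] says that a one-dimensional system arises from a Hecke character. Khare remarks that it suffices for $\Lambda$ to have density one. He conjectures that integral systems are motivic, and that systems lift to characteristic zero, have bounded conductor, and are pure when irreducible. He later treated abelian systems of any dimension [K2], and Böckle [Bö] extended this to global fields.

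For smaller $\Lambda$, Jones [J] treated the case $K=L=\mathbf Q$, $S=\emptyset$, $n=1$, in the language of local power maps. He showed that a system not coming from a power of the norm satisfies
$$\pi_\Lambda(x)\ll \pi(x)\,\frac{\log\log\log\log x}{\log\log\log x}.$$

In dimension two over $\mathbf Q$, Serre's conjecture implies that an odd system is modular *if its conductors and Serre weights are bounded* ([S2, §4], [KW, I, §10]). For $\lambda$-adic systems the weight bound comes from an assumption in $p$-adic Hodge theory. Results towards the Fontaine–Mazur conjecture likewise assume the de Rham property; see [T]. Khare's definition imposes nothing at $p$, and neither does Serre's original $\lambda$-adic definition [S1, Ch. I]. I know of no earlier result that derives a weight bound for non-abelian systems of this generality.

### New results

**Theorem 1.** *Let $d=[K:\mathbf Q]$ and suppose that*
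$$\limsup_{x\to\infty}\frac{\log\pi_\Lambda(x)}{\log x}>\frac d{d+1}.$$
*Then for every one-dimensional compatible system on $\Lambda$ there is an algebraic Hecke character $\psi$ of $K$, unramified outside $S$, with $f_r=T-\psi(r)$ for all $r\notin S$.*

For an algebraic number $a$, let $\|a\|$ be the maximum of $1$ and the absolute values of its conjugates. In the next theorem we take $S\ne\emptyset$, which can always be arranged.

**Theorem 2.** *Let $(\rho_\lambda)_{\lambda\in\Lambda}$ be an integral two-dimensional compatible system for $G_{\mathbf Q}$, with $f_r=T^2-a_rT+d_r$. Assume that $\Lambda$ has positive lower density, that the $\rho_\lambda$ are odd, and that*
$$\log\|a_r\|=o(\sqrt r).\tag{G}$$
*Then there are an integer $j$ and a normalized Hecke eigenform $g$, cuspidal or Eisenstein, of some weight $\kappa\ge1$ and character $\varepsilon$, with level supported on $S$, such that*
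$$f_r=T^2-r^ja_r(g)\,T+\varepsilon(r)r^{\kappa-1+2j}\qquad(r\notin S).$$

Thus the system is the reduction of a Tate twist of the $\lambda$-adic system attached to $g$. By the standard properties of that system, it is motivic, it lifts, it has bounded conductor, and it is pure if irreducible.

Every pure or motivic system satisfies $\|a_r\|\le r^{O(1)}$. So for odd integral two-dimensional systems over $\mathbf Q$, being motivic is equivalent to (G). We do not prove that (G) is automatic, and we do not treat even systems.

**Corollary 3.** *Let $\Lambda$ have positive lower density. For $\lambda\in\Lambda$, let $\tilde\rho_\lambda:G_{\mathbf Q}\to GL_2(L_\lambda)$ be continuous, semisimple, odd, and unramified outside $S\cup\{p\}$. Suppose that the Frobenius polynomials outside $S\cup\{p\}$ lie in $\mathcal O_L[T]$, are independent of $\lambda$, and satisfy (G). Then the system is modular up to a Tate twist. In particular, the $\tilde\rho_\lambda$ are de Rham, with Hodge–Tate weights independent of $\lambda$.*

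*Proof.* Apply Theorem 2 to the semisimplified reductions, then use Chebotarev's theorem. ∎

**Corollary 4.** *Let $f:\mathbf Q^\times\to\mathbf Q$ be a function not of the form $a\mapsto a^k$. Consider the primes $p$ for which there is $k_p$ with $f(a)\equiv a^{k_p}\pmod p$ for all $a$ prime to $p$. The number of such $p\le x$ is $O_{f,\epsilon}(x^{1/2+\epsilon})$.*

*Proof.* Otherwise apply Theorem 1 to the powers $\chi_p^{k_p}$ of the mod $p$ cyclotomic characters. We get $f(r)=r^k$ for all primes $r$. Dirichlet's theorem gives $k_p\equiv k\pmod{p-1}$. So $f(a)-a^k$ is divisible by infinitely many primes, and is zero. ∎

### Methods

Theorem 1 rests on a mod $p$ analogue of the six exponentials theorem. Its proof uses Laurent's interpolation determinants (see [W]) and a divisibility argument like that of [HB].

Theorem 2 starts from Serre's conjecture and uses two auxiliary functions. The idea of forcing an auxiliary function to vanish by reducing it modulo many primes comes from the algebraicity theorems of [CC] and [Bo]. Auxiliary polynomials in Eisenstein series are familiar from [N].

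## 2. Dimension one

We use Philippon's zero estimate ([P]; [W, Ch. 5]) in the following form. Let $\Sigma\subset(\mathbf C^\times)^n$ be finite and contain $1$, and let $\Sigma[n]$ be the set of products of $n$ elements of $\Sigma$. Suppose a nonzero polynomial of degree at most $D\ge 1$ in each variable vanishes on $\Sigma[n]$. Then $|\xi(\Sigma)|\le c_nD^n$ for some nontrivial algebraic character $\xi$ of $\mathbf G_m^n$, where $c_n$ depends only on $n$.

**Proposition 5.** *Let $\mathcal G$ be an abelian group and $\phi:\mathcal G\to(L^\times)^n$ a homomorphism. Suppose that $\xi\phi(\mathcal G)$ has infinite rank for every nontrivial algebraic character $\xi$. Given $C,\epsilon>0$, there is a finitely generated subgroup $\mathcal G_0$ with the following property.*

*If $M\ge2$ and $\mathcal H\subset\mathcal G_0$ has index at most $M^C$, then there are $O(M^{1/n+\epsilon})$ primes $\lambda$ modulo which $\phi(\mathcal H)$ has at most $M$ elements. The implied constant is independent of $M$ and $\mathcal H$.*

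Here we ignore the finitely many $\lambda$ at which a coordinate of an element of $\phi(\mathcal G_0)$ is not a unit.

*Proof.* Fix an integer $s>(C+1)/\epsilon$. For finitely generated $\mathcal G_0$, the map $\xi\mapsto\xi\phi$ extends to a linear map
$$\mathbf Q^n\to\mathrm{Hom}(\mathcal G_0\otimes\mathbf Q,\ L^\times\otimes\mathbf Q).$$
The locus where the image has rank less than $s$ is Zariski closed in $\mathbf Q^n$. These loci shrink as $\mathcal G_0$ grows, and their intersection is $\{0\}$. By noetherianity, one of them equals $\{0\}$. Fix this $\mathcal G_0$ and a finite set of generators $g_i$.

We may assume $M$ is large. Put $Z=\lceil M^\epsilon\rceil$ and $D=\lceil(2M)^{1/n}\rceil$. Let $\Sigma$ be the image under $\phi$ of the elements of $\mathcal H$ of the form $\prod g_i^{t_i}$ with $|t_i|\le Z$.

Given a nontrivial $\xi$, choose $s$ generators with independent images under $\xi\phi$. Among the $Z^s$ words in them with exponents in $[1,Z]$, at least $Z^sM^{-C}$ lie in one coset of $\mathcal H$. Dividing by one of these words gives
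$$|\xi(\Sigma)|\ge Z^sM^{-C}>c_nD^n.$$

By the zero estimate, the $R=(D+1)^n\ge2M$ monomials of degree at most $D$ in each variable are linearly independent on $\Sigma[n]$. So their values at some $R$ points of $\Sigma[n]$ form a nonsingular matrix, with one row for each point. Multiply all entries by $b^{DZ}$, for a suitable fixed positive integer $b$. They become algebraic integers of size $e^{O(DZ)}$, and the determinant has norm at most $e^{O(RDZ)}$.

For each $\lambda$ being counted, the matrix has at most $M$ distinct rows modulo $\lambda$. Hence $\lambda^{R-M}$ divides the determinant. Since $R-M\ge R/2$, there are $O(DZ)$ such $\lambda$. ∎

### Proof of Theorem 1

Enlarge $L$ so that there are $d$ embeddings $\sigma_i:K\to L$. We freely discard finitely many $\lambda$. Call a subset $\Lambda'\subset\Lambda$ *thin* if $\pi_{\Lambda'}(x)\ll_\epsilon x^{d/(d+1)+\epsilon}$ for every $\epsilon>0$. By hypothesis, $\Lambda$ is not thin.

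Write $f_r=T-f(r)$. Compatibility forces $f(r)\neq0$, so $f$ extends multiplicatively to fractional ideals prime to $S$. Put $\mathcal U=\prod_{v\in S}(1+v\mathcal O_v)$. Let $\mathcal G$ be the group of totally positive $\gamma\in K^\times$ whose image in $\prod_{v\in S}K_v^\times$ lies in $\mathcal U$.

Class field theory gives $\mathbf F_\lambda^\times$-valued characters $\eta_\lambda$ of $\mathcal U$ and $\omega_\lambda$ of $(\mathcal O_K/p)^\times$ such that
$$f(\gamma)\equiv\eta_\lambda(\gamma)\,\omega_\lambda(\gamma)\pmod\lambda.\tag{1}$$
This holds for $\gamma\in\mathcal G$ prime to $p$, provided $f(r)$ is a $\lambda$-unit for all $r$ occurring in $\gamma$. In particular, it holds on any given finitely generated subgroup for all but finitely many $\lambda$.

Call a positive integer an *$S$-number* if all its prime factors lie below $S$. The order $t_\lambda$ of $\eta_\lambda$ is an $S$-number dividing $p^{D_0}-1$, where $D_0=[L:\mathbf Q]!$. So the least common multiple $t(x)$ of the $t_\lambda$ with $p\le x$ is $x^{O(1)}$. Let $\mathcal G(x)$ be the inverse image of $\mathcal U^{t(x)}$ in $\mathcal G$. Since $\mathcal U$ is topologically finitely generated, $\mathcal G(x)$ has index at most $x^{C_0}$ for a constant $C_0$. It is killed by every $\eta_\lambda$ with $p\le x$.

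By Chebotarev's theorem, infinitely many prime ideals of $K$ have a generator $\gamma\in\mathcal G$ and lie over a rational prime that splits completely in $L$. Call such $\gamma$ *split*. For split $\gamma$, the ideals $\sigma_i(\gamma)\mathcal O_L$ are proper, squarefree and pairwise coprime. Hence every nontrivial monomial in the $\sigma_i$ has image of infinite rank on $\mathcal G$.

**Step 1: a relation up to a finitely generated group.** Let $\phi=(\sigma_1,\dots,\sigma_d,f)$ and suppose it satisfies the hypothesis of Proposition 5. Take $\mathcal H=\mathcal G_0\cap\mathcal G(x)$ and $M=x^d$. For $p\le x$, with finitely many exceptions independent of $x$, (1) shows that $\phi(\gamma)\bmod\lambda$ depends only on $\gamma\bmod p$ for $\gamma\in\mathcal H$. The proposition then makes $\Lambda$ thin, a contradiction.

So there are integers $e\ge1$ and $n_i$ such that
$$f'=f^e\prod\sigma_i^{-n_i}$$
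has image of finite rank on $\mathcal G$. This image consists of units outside a finite set of primes, so it is finitely generated, say by $u$ elements.

Discard that finite set of primes from $\Lambda$. Some power of each $r\notin S$ has a generator in $\mathcal G$, so $f(r)$ is now a $\lambda$-unit whenever $r\nmid p$. Thus (1) holds for all $\gamma\in\mathcal G$ prime to $p$. For these $\gamma$,
$$f'(\gamma)\equiv\eta_\lambda(\gamma)^e\,\omega'_\lambda(\gamma)\pmod\lambda,\tag{2}$$
where $\omega'_\lambda$ is a character of $(\mathcal O_K/p)^\times$. Let $o_\lambda$ be its order.

**Step 2: the $\lambda$ with $o_\lambda>1$ form a thin set.** Put $y=x^{d/(d+1)}$.

Suppose a prime $\ell$ divides $o_{\lambda_0},\dots,o_{\lambda_u}$, where the residue characteristics $p_i$ are distinct. Consider the subgroup of elements of $\mathcal G$ that are prime to all $p_i$ and killed by all $\eta_{\lambda_i}$. By weak approximation it surjects onto $\prod(\mathcal O_K/p_i)^\times$, and so, through the $\omega'_{\lambda_i}$, onto $(\mathbf Z/\ell)^{u+1}$. By (2) this surjection factors through $f'$. That is impossible, since subgroups of $f'(\mathcal G)$ are generated by $u$ elements. Hence only $O(y)$ primes $\lambda$ have $1<o_\lambda\le y$.

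If $p\le x$ and $o_\lambda>y$, the elements of $\ker f'\cap\mathcal G(x)$ prime to $p$ reduce into $\ker\omega'_\lambda$. This kernel has at most $x^d/y=y^d$ elements. Apply Proposition 5 to the group $\ker f'$, with $\phi=(\sigma_1,\dots,\sigma_d)$ and $M=y^d$. Its hypothesis holds because $\mathcal G/\ker f'$ is finitely generated. It shows that there are $O(y^{1+\epsilon})$ such $\lambda$.

**Step 3: $f'(\mathcal G)$ is finite.** Suppose it contains an element $z$ of infinite order. By (2), all but finitely many $\lambda$ with $o_\lambda=1$ divide $z^{t_\lambda}-1$.

There are $x^{o(1)}$ $S$-numbers $t\le x^{D_0}$. Each equals $t_\lambda$ for only $O(\sqrt x)$ of these $\lambda$ with $p\le x$:

- if $t\le\sqrt x$, the nonzero number $z^t-1$ has $O(t)$ prime divisors;
- if $t>\sqrt x$, the congruence $p^{D_0}\equiv1\pmod t$ confines $p$ to $O(1)$ classes modulo $t$.

So the $\lambda$ with $o_\lambda=1$ also form a thin set. With Step 2, this is a contradiction.

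**Step 4: conclusion.** Taking valuations of $f'(\gamma)$ for a split $\gamma$ shows that $e\mid n_i$ for all $i$. Hence $\zeta=f\prod\sigma_i^{-n_i/e}$ maps $\mathcal G$ into the roots of unity of $L$.

Choose $\lambda,\lambda'\in\Lambda$, of distinct residue characteristics $p,p'$, modulo which these roots of unity stay distinct. Choose a modulus $\mathfrak m$ with support $S$ through which $\eta_\lambda$ and $\eta_{\lambda'}$ factor. By (1), $\zeta$ kills the totally positive elements that are multiplicatively congruent to $1$ modulo $\mathfrak mp$, and likewise modulo $\mathfrak mp'$. By weak approximation, every totally positive $\gamma\equiv1\pmod{\mathfrak m}$ is a product of one element of each kind. So $f(\gamma)=\prod\sigma_i(\gamma)^{n_i/e}$ for all such $\gamma$. This says that $f$ is an algebraic Hecke character modulo $\mathfrak m$. ∎

## 3. Three lemmas on quasimodular forms

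Fix $\overline{\mathbf Q}\subset\mathbf C$ and $N\ge5$. Write $M_h=M_h(\Gamma_1(N))$, and let $\mu$ be the degree of $X_1(N)\to X(1)$. Let $E_h$ be the level one Eisenstein series with constant term $1$. Put $P=E_2/12$ and $\theta=q\,d/dq$. Negative powers of $\theta$ act on series without constant term.

We recall some standard facts [Z, §5]. The series $E_2,E_4,E_6$ are algebraically independent. A quasimodular form of weight $h$ can be written uniquely as $f=\sum f_iP^i$ with $f_i\in M_{h-2i}$. We have $\theta P=P^2-E_4/144$, and $\theta f-hPf\in M_{h+2}$ for $f\in M_h$.

Let $\delta=\partial/\partial P$, and let $H$ be the derivation that multiplies a form by its weight. Then
$$[\delta,\theta]=H,\qquad[H,\delta]=-2\delta.\tag{3}$$
Define a ring homomorphism $f\mapsto f^*$ by
$$f^*=\sum_j\delta^jf\,\frac{X^j}{j!}=\sum_if_i\,(P+X)^i.$$

Write $[\alpha]_j=\alpha(\alpha-1)\cdots(\alpha-j+1)$. For $F\in q\mathbf C[[q]]$ put
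$$\Phi(\alpha,\beta;F)=\sum_{j\ge0}\frac{[\alpha]_j[\beta]_j}{j!}\,(\theta^{-j}F)\,X^j.$$
Then
$$\partial_X\Phi(\alpha,\beta;F)=\alpha\beta\,\Phi(\alpha-1,\beta-1;\theta^{-1}F).\tag{4}$$
For $G\in M_k$, (3) gives $\delta\theta^mG=m(k+m-1)\theta^{m-1}G$. So if $G$ has no constant term,
$$(\theta^mG)^*=\Phi(m,\,k+m-1;\,\theta^mG).\tag{5}$$

**Lemma 6.** *Let $F=q+\cdots$ converge for $|q|<1$, and let $\alpha,\beta\in\mathbf C$. Suppose that*
$$\sum_{l=0}^sB_l^*\,\partial_X^l\Phi(\alpha,\beta;F)=0,$$
*with $B_l\in\mathbf C[E_2,E_4,E_6]$ and $B_s\ne0$. Then $\alpha$ or $\beta$ is a nonnegative integer.*

*Proof.* Specialize $q$ to a point $q_0$ with $0<|q_0|<1$ and $B_s(q_0)\ne0$. We get a linear differential equation in $X$, with polynomial coefficients, whose leading coefficient is nonzero at $X=0$. Every formal power series solution therefore has positive radius of convergence.

Now $(\theta^{-j}F)(q_0)\to q_0\neq0$ as $j\to\infty$. If neither $\alpha$ nor $\beta$ is a nonnegative integer, the ratio of consecutive coefficients of the specialized $\Phi$ is asymptotic to $j$. Its radius of convergence is then zero, a contradiction. ∎

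For each $\lambda$ with $p\nmid6N$, fix a place of $\overline{\mathbf Q}$ above it. Call $\sum f_iP^i$ *$\lambda$-integral* if the $q$-expansions of the $f_i$ are algebraic and integral at this place. Both $\theta$ and $\delta$ preserve this property.

Let $\overline M_h\subset\overline{\mathbf F}_p[[q]]$ be the space of reductions of $\lambda$-integral elements of $M_h$. By the $q$-expansion principle [DI, §12.3], its elements are expansions of sections of $\omega^h$ on the smooth connected curve $X_1(N)_{\overline{\mathbf F}_p}$. Here $\deg\omega=\mu/12$. In particular, a nonzero element of $\overline M_h$ has $q$-order at most $\mu h$.

We have $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2\pmod p$, and the sections $\overline E_{p-1}$ and $\overline E_{p+1}$ have no common zero [SD, §3]. Thus $\overline M_h\subset\overline M_{h+p-1}$. Replacing $P$ by $E_{p+1}/12$ shows that a $\lambda$-integral quasimodular form $f$ of weight $h$ and degree at most $l$ in $P$ satisfies
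$$\bar f\in\overline M_{h+l(p-1)}.\tag{6}$$
In particular, $\bar f\in\overline M_{hp}$.

**Lemma 7.** *Let $f$ be a $\lambda$-integral quasimodular form of weight $h<l(p-1)$. If $f^*\bmod\lambda$ is divisible by $X^l$, then $f^*\equiv0\pmod\lambda$.*

*Proof.* Suppose not, and let $i_0$ be the largest index with $\bar f_{i_0}\neq0$. Let $x$ be a zero of $\overline E_{p-1}$, of order $a$, and let $s$ be a rational section generating $\omega$ at $x$. The polynomial
$$\sum_i\bar f_i\,s^{2i-h}\,T^i$$
has coefficients in the local ring at $x$. Comparing $q$-expansions shows that the rational function $\overline E_{p+1}/(12s^2\overline E_{p-1})$ is a root of multiplicity at least $l$. This function has a pole of order $a$ at $x$.

By Gauss's lemma, the leading coefficient of the polynomial vanishes to order at least $la$ at $x$. This holds for every $x$, so $\bar f_{i_0}/\overline E_{p-1}^{\,l}$ is a nonzero regular section of a negative power of $\omega$. That is impossible. ∎

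**Lemma 8.** *Let $\Lambda$ have positive lower density, with $p\nmid 6N$ throughout. Fix $s\ge1$ and $c_0>0$, and let $y(W,n)$ be one of the two functions $\sqrt n$ and $n/W$. For each positive integer $W$, suppose we are given $W^3$ vectors $\mathbf h_\nu\in\mathcal O_L[[q]]^s$. Put $n_0=\lfloor W^3/(2s[L:\mathbf Q])\rfloor$. Assume the following for large $W$ and all $n\ge n_0$.*

*(a) All coefficients $a$ of $q^0,\dots,q^n$ in the $\mathbf h_\nu$ satisfy $\log\|a\|=o(y(W,n))$ as $W\to\infty$, uniformly in $n$ and $\nu$.*

*(b) If $\lambda\in\Lambda$ and $p\le c_0\,y(W,n)$, then for each coordinate there is $h<n/\mu$ such that this coordinate of every $\mathbf h_\nu$ reduces into $\overline M_h$.*

*Then for large $W$ the $\mathbf h_\nu$ are linearly dependent over $\mathbf Z$.*

*Proof.* The condition $\sum z_\nu\mathbf h_\nu\equiv0\pmod{q^{n_0}}$ amounts to at most $W^3/2$ linear equations over $\mathbf Z$. By Siegel's lemma and (a), it has a nonzero integer solution with $\log\max|z_\nu|=o(y(W,n_0))$.

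Suppose a coordinate of the sum is nonzero, with leading term $aq^n$, where $n\ge n_0$. Put $y=y(W,n)$. By (a), $\log|N_{L/\mathbf Q}(a)|=o(y)$.

By (b), this coordinate vanishes identically modulo every $\lambda\in\Lambda$ with $p\le c_0y$, since its order exceeds $\mu h$. All these $p$ divide $N_{L/\mathbf Q}(a)$. Positive lower density now gives $\log|N_{L/\mathbf Q}(a)|\gg y$, a contradiction for large $W$. ∎

## 4. Proof of Theorem 2

The conclusion concerns only the polynomials $f_r$. So we may shrink $\Lambda$, as long as it keeps positive lower density.

### 4.1. The $q$-series and its reductions

Theorem 1, applied to the determinants, gives $d_r=\varepsilon(r)r^{w-1}$. Here $\varepsilon$ is a Dirichlet character unramified outside $S$, and $w$ is an integer, with $w\ge1$ by integrality. Define $F=\sum_{n\ge1}a_nq^n\in\mathcal O_L[[q]]$ by the formal identity
$$\sum a_nn^{-s}=\prod_{r\notin S}(1-a_rr^{-s}+d_rr^{-2s})^{-1}.$$

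Fix $\epsilon>0$. By (G) and the recursion for $a_{r^e}$, we have $\log\|a_{r^e}\|\le e(\epsilon\sqrt r+O_\epsilon(1))$. If $n=r_1\cdots r_t$ is a product of primes, then $\sum(\sqrt{r_i}-1)\le\sqrt n$ and $t\le\log_2n$. Since $\epsilon$ is arbitrary, we get
$$\|a_n\|\ll_\epsilon e^{\epsilon\sqrt n}\qquad\text{for every }\epsilon>0.\tag{7}$$

**Lemma 9.** *After shrinking $\Lambda$, there is $N\ge5$, with set of prime factors $S$, such that the following holds. For each $\lambda\in\Lambda$ there are integers $k,m$ and a $\lambda$-integral $G\in M_k$ without constant term satisfying*
$$2\le k\le p+1,\qquad0\le m\le p-2,\qquad k+2m\equiv w\pmod{p-1},$$
$$\theta^iF\equiv\theta^{m+i}G\pmod\lambda\qquad(i\ge1).\tag{8}$$

*Proof.* Discard $p=2,3$ and $p\in S$. For $\ell\in S$, the image of wild inertia at $\ell$ is an $\ell$-subgroup of $GL_2(\mathbf F_\lambda)$. Its order $\ell^c$ therefore divides $(p^{2D_0}-1)^2$, where $D_0=[L:\mathbf Q]!$. The density of primes $p$ with $\ell^a\mid p^{2D_0}-1$ tends to zero as $a\to\infty$. So after shrinking $\Lambda$ we may assume that $c$ is bounded.

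The conductor exponent at $\ell$ is at most $2(1+c+1/(\ell-1))$ by [S2, §4.9]. Hence all prime-to-$p$ conductors divide a fixed $N_0\ge5$ whose set of prime factors is $S$.

Let $\chi$ be the mod $p$ cyclotomic character. If $\rho_\lambda$ is absolutely irreducible, some twist $\rho_\lambda\otimes\chi^{-m}$ has Serre weight $k\in[2,p+1]$ by [S2, §2]. Serre's conjecture, proved in [KW] and [Ki], says that this twist comes from a normalized cuspidal eigenform $G_0$ of weight $k$ whose level is the prime-to-$p$ conductor.

Otherwise, over $\overline{\mathbf F}_p$ we can write $\rho_\lambda\otimes\chi^{-m}=\psi_1\oplus\psi_2\chi^{k-1}$, with $3\le k\le p+1$ and the $\psi_i$ unramified at $p$. Take Teichmüller lifts of the $\psi_i$. Oddness gives $\psi_1\psi_2(-1)=(-1)^k$. Let $G_0$ be the Eisenstein series whose $n$th coefficient, for $n\geq 1$, is $\sum_{t\mid n}\psi_1(n/t)\psi_2(t)t^{k-1}$. It has weight $k$ and level dividing $N_0$.

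In both cases, delete from $G_0$ all terms whose index is not prime to $N_0$. The result $G=\sum b_nq^n$ has level $N=N_0^2$, integral coefficients and no constant term. The Hecke recursions give $a_n\equiv n^mb_n$ for $p\nmid n$, which implies (8). Comparing determinants on inertia at $p$ gives $k+2m\equiv w$. ∎

From now on, $k$, $m$ and $G$ depend on $\lambda$.

### 4.2. Bounding the twist

**Proposition 10.** *There is a positive integer $C$ such that $m\le C$ or $m\ge p-C$ for all but finitely many $\lambda\in\Lambda$.*

*Proof.* For $0\le b,c<W$ and $4\le i<W+4$, put
$$Y_{bci}=E_2^{\,6W-2b-3c-i}E_4^{\,b}E_6^{\,c}.$$
This monomial has weight $12W-2i$. Consider the $W^3$ vectors
$$\mathbf h_{bci}=\bigl(i^u\,(\delta^vY_{bci})\,\theta^{i-j}F\bigr)_{0\le u\le6,\ 0\le v,j\le3}.$$

We check the hypotheses of Lemma 8 with $y=\sqrt n$. The coefficients of $E_2,E_4,E_6$ grow polynomially. By (7), the coefficients of $\mathbf h_{bci}$ up to $q^n$ therefore have logarithmic size $O(W\log n)+o(\sqrt n)$. This is $o(\sqrt n)$ because $W\ll n^{1/3}$, so (a) holds.

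By (8), coordinate $(u,v,j)$ is congruent to a $\lambda$-integral quasimodular form of weight
$$h=12W+k+2m-2v-2j\le12W+3p.$$
This weight does not depend on $b,c,i$. By (6), the coordinate reduces into $\overline M_{hp}$. For $p\le\sqrt n/(16\mu)$ and large $W$ we have $\mu hp<n$, so (b) holds.

Now fix a large $W$. Lemma 8 gives $B_i\in\mathbf Z[E_2,E_4,E_6]$, of weight $12W-2i$ and not all zero, such that
$$\sum_ii^u\,(\delta^vB_i)\,\theta^{i-j}F=0\qquad(0\le u\le6,\ 0\le v,j\le3).\tag{9}$$

For $\lambda\in\Lambda$, put $\Psi=\sum_iB_i\,\theta^{m+i}G$. By (5),
$$\Psi^*=\sum_iB_i^*\,\Phi(m+i,\,k+m+i-1;\,\theta^{m+i}G).$$
By (8), its coefficient of $X^l$, for $l\le3$, is congruent to
$$\sum_{v+j=l}\frac1{v!\,j!}\sum_i[m+i]_j\,[k+m+i-1]_j\,(\delta^vB_i)\,\theta^{i-j}F.$$
This is zero by (9), because $[m+i]_j[k+m+i-1]_j$ is a polynomial in $i$ of degree at most $6$. For large $p$, the weight of $\Psi$ is at most $12W+3p<4(p-1)$. Lemma 7 therefore gives
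$$\Psi^*\equiv0\pmod\lambda.\tag{10}$$

For large $p$ we have $k+2m=w+e(p-1)$ with $e\in\{0,1,2,3\}$. We treat each $e$ separately. Note that $k+m-1\equiv w-e-1-m\pmod p$. For an indeterminate $t$, put
$$\Theta(t)=\sum_iB_i^*\,\Phi(t+i,\,w-e-1-t+i;\,\theta^iF)\in L[t][[q,X]].$$
By (8) and (10), any fixed coefficient of $\Theta$ vanishes modulo $\lambda$ at $t=m$, for all but finitely many $\lambda$ with the given $e$. Let $Q$ generate the ideal of $L[t]$ generated by these coefficients. It is a combination of finitely many of them, so $Q(m)\equiv0\pmod\lambda$ for all but finitely many such $\lambda$.

Every complex zero $t_0$ of $Q$ is an integer. Indeed, $\Theta(t_0)=0$. If $t_0\notin\mathbf Z$, then (4) shows that each $\Phi$ in this sum is a nonzero constant times the $(W+3-i)$th derivative of the $\Phi$ with index $W+3$. This contradicts Lemma 6.

So $Q\ne0$, and $m$ is congruent modulo $p$ to one of finitely many fixed integers. ∎

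Discard the exceptional $\lambda$. Since $\theta^p\equiv\theta\pmod p$, we have $\theta^{C+1}F\equiv\theta^{m'}G$, where $1\le m'\le2C+1$ and $m'\equiv m+C+1\pmod{p-1}$. By (6), this reduction lies in $\overline M_{k+m'(p+1)}$.

Twist the system by $\chi^{C+1}$. This replaces $F$ by $\theta^{C+1}F$ and $w$ by $w+2C+2$, and it preserves (7). We may therefore assume that
$$\overline F\in\overline M_{w+C_1(p-1)}\qquad\text{for all }\lambda\in\Lambda,\tag{11}$$
with $C_1$ independent of $\lambda$.

### 4.3. An algebraic relation

Apply Lemma 8, with $s=1$ and $y=n/W$, to the series
$$E_2^{\,(5+w)W-2b-3c-wi}\,E_4^{\,b}\,E_6^{\,c}\,F^{2i}\qquad(0\le b,c,i<W).$$
If $F$ is given weight $w$, all these monomials have the same weight. By (6) and (11), they reduce into a single $\overline M_h$ with $h=O(Wp)$. This gives (b).

By (7) and the Cauchy–Schwarz inequality, their coefficients up to $q^n$ have logarithmic size at most $O_\epsilon(W\log n)+\epsilon\sqrt{2Wn}$, for every $\epsilon>0$. For $n\gg W^3$ this is $o(n/W)$, which gives (a).

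Put $\mathcal A=\overline{\mathbf Q}[E_2,E_4,E_6]$. We have found a nonzero weighted homogeneous $R\in\mathcal A[Y]$, with $Y$ of weight $w$, such that $R(F)=0$. Choose such an $R$ of least degree in $Y$. Then $R_Y(F)\ne0$.

### 4.4. Lowering the weight

Let $\mathcal K$ be the algebraic closure of $\operatorname{Frac}\mathcal A$ in the field of Puiseux series in $q$ over $\overline{\mathbf Q}$. The derivations $\theta,\delta,H$ extend uniquely to $\mathcal K$. By uniqueness, (3) persists and $\theta$ is still $q\,d/dq$. All three derivations preserve the finite extension
$$\mathcal K_0=(\operatorname{Frac}\mathcal A)(F)\subset\overline{\mathbf Q}((q)).$$

Differentiating $R(F)=0$ and using Euler's identity gives
$$HF=wF,\qquad\delta F=-(\delta R)(F)/R_Y(F),\tag{12}$$
where $\delta$ acts on the coefficients of $R$. A modular form $f$ of weight $h$ on a congruence subgroup, with algebraic coefficients, satisfies a weighted homogeneous equation over $\overline{\mathbf Q}[E_4,E_6]$. So in the same way $f\in\mathcal K$, $Hf=hf$ and $\delta f=0$.

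Write $q=e^{2\pi i\tau}$. For $u\in\mathbf Q_{>0}$ and $v\in\mathbf Q$, let $\sigma=\sigma_{u,v}$ be the substitution $\tau\mapsto u\tau+v$ on Puiseux series. The series $\sigma E_4$, $\sigma E_6$ and $u\,\sigma P-P$ are modular forms on congruence subgroups. Hence $\sigma$ preserves $\mathcal K$. Moreover,
$$\delta\sigma=u^{-1}\sigma\delta,\qquad\theta\sigma=u\,\sigma\theta\tag{13}$$
hold on $\mathcal A$, and therefore on $\mathcal K$.

On Laurent series, the usual operators $V_r$ and $U_r$ are $\sigma_{r,0}$ and $r^{-1}\sum_{b=0}^{r-1}\sigma_{1/r,b/r}$. The Euler product defining $F$ says that
$$U_\ell F=0\quad(\ell\in S),\qquad\bigl(U_r+\varepsilon(r)r^{w-1}V_r\bigr)F=a_rF\quad(r\notin S).\tag{14}$$

By (13), $\theta\delta$ commutes with every $U_r$ and $V_r$. So the Laurent series $\theta\delta F$ also satisfies (14). A Laurent series satisfying (14) has no pole, since $V_r$ multiplies the order of a pole by $r$. It has no constant term, since $S\ne\emptyset$. It is then determined by its coefficient of $q$. Hence $\theta\delta F$ is a constant multiple of $F$.

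Write this constant as $\alpha\beta$, with $\alpha+\beta+1=w$. By (3), $H\delta F=(\alpha+\beta-1)\delta F$, and
$$\theta\delta(\delta F)=(\delta\theta-H)\delta F=(\alpha-1)(\beta-1)\,\delta F.$$
By (13) and (14), each $\delta^jF$ is killed by $U_\ell$ for $\ell\in S$, so it has no constant term. Induction now gives
$$\delta^jF=[\alpha]_j[\beta]_j\,\theta^{-j}F.$$
In other words, the Taylor homomorphism $f\mapsto f^*=\sum_j\delta^jf\,X^j/j!$ on $\mathcal K_0$ sends $F$ to $\Phi(\alpha,\beta;F)$.

Since $\mathcal K_0$ is finite over $\operatorname{Frac}\mathcal A$, there is a nontrivial relation $\sum_lB_l\,\delta^lF=0$ with $B_l\in\mathcal A$. Apply the Taylor homomorphism, which turns $\delta$ into $\partial_X$. Lemma 6 then shows that $\delta^jF=0$ for large $j$.

Let $j$ be the largest integer with $\delta^jF\ne0$, and put
$$g=\theta^{-j}F,\qquad\kappa=w-2j.$$
Then $g$ is a nonzero constant multiple of $\delta^jF$. So $\delta g=0$ and $Hg=\kappa g$. By (12), $g$ is a quotient of weighted homogeneous polynomials in $E_2,E_4,E_6,F$ whose weights differ by $\kappa$.

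### 4.5. The series $g$ is a classical eigenform

Let $J$ be the modular invariant and let $\mathcal M$ be the function field of $X_1(N)$ over $\overline{\mathbf Q}$. Choose a nonzero quotient $g_0$ of modular forms on $\Gamma_1(N)$, with algebraic coefficients, of weight $\kappa$. This is possible because $N\ge5$.

The element $g/g_0$ is killed by $\delta$ and $H$. So are the coefficients of its minimal polynomial over $\operatorname{Frac}\mathcal A$, which therefore lie in $\overline{\mathbf Q}(J)$. Thus $\mathcal M(g/g_0)$ is finite over $\overline{\mathbf Q}(J)$. Choose a primitive element $z=z_0+c\,g/g_0$, with $z_0\in\mathcal M$ and $c\in\overline{\mathbf Q}$. Let $\Pi(J,z)=0$ be its irreducible equation over $\overline{\mathbf Q}$.

For all but finitely many $\lambda\in\Lambda$, these series have reductions modulo $\lambda$. By (6) and (11), the reduction of $g/g_0$ is a quotient of mod $p$ modular forms whose weights agree modulo $p-1$. Hence $\bar z$ lies in the function field of $X_1(N)_{\overline{\mathbf F}_p}$, which has degree $\mu$ over $\overline{\mathbf F}_p(J)$.

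By the Bertini–Noether theorem, $\Pi$ stays absolutely irreducible, with the same degrees, modulo almost all primes. So $\deg_z\Pi\le\mu$, which forces $g/g_0\in\mathcal M$. Thus $g$ is a meromorphic modular form of weight $\kappa$ on $\Gamma_1(N)$.

By (7), $g$ is holomorphic on the upper half-plane, and $\log^+|g(x+iy)|=o(1/y)$ as $y\to0$. A pole at the cusp represented by $x\in\mathbf Q$ would give $\log|g(x+iy)|\gg1/y$. Hence $g\in M_\kappa$. Since $g$ is nonconstant, $\kappa\ge1$.

Finally, let $r\notin S$. By (14),
$$\bigl(U_r+\varepsilon(r)r^{\kappa-1}V_r\bigr)g=r^{-j}a_r\,g.$$
Compare this with the Hecke operator $T_r=U_r+r^{\kappa-1}V_r\langle r\rangle$, which preserves $M_\kappa$. We find that $V_r(\langle r\rangle g-\varepsilon(r)g)\in M_\kappa$. For $r\nmid N$, if both $f$ and $V_rf$ lie in $M_\kappa$, then $f=0$; apply [M, Theorem 4.6.4] to each character component. Therefore
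$$\langle r\rangle g=\varepsilon(r)g,\qquad T_rg=r^{-j}a_r\,g.$$
Also $U_\ell g=0$ for $\ell\in S$, and $g=q+\cdots$. So $g$ is a normalized eigenform, with $a_r=r^ja_r(g)$ and $d_r=\varepsilon(r)r^{\kappa-1+2j}$. Undoing the twist of §4.2 only changes $j$. This proves Theorem 2. ∎

## References

[Bö] G. Böckle, *Algebraic Hecke characters and strictly compatible systems of abelian mod $p$ Galois representations over global fields*, Manuscripta Math. 140 (2013).

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[CC] D. V. Chudnovsky and G. V. Chudnovsky, *Applications of Padé approximations to the Grothendieck conjecture on linear differential equations*, in Lecture Notes in Math. 1135 (1985).

[DI] F. Diamond and J. Im, *Modular forms and modular curves*, in CMS Conf. Proc. 17 (1995).

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

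[J] N. Jones, *A local-global principle for power maps*, arXiv:1406.1946.

[K1] C. Khare, *Compatible systems of mod $p$ Galois representations II*, arXiv:math/0210390; published as *Compatible systems of mod $p$ Galois representations and Hecke characters*, Math. Res. Lett. 10 (2003).

[K2] C. Khare, *Reciprocity law for compatible systems of abelian mod $p$ Galois representations*, Canad. J. Math. 57 (2005).

[KW] C. Khare and J.-P. Wintenberger, *Serre's modularity conjecture (I), (II)*, Invent. Math. 178 (2009).

[Ki] M. Kisin, *Modularity of 2-adic Barsotti–Tate representations*, Invent. Math. 178 (2009).

[M] T. Miyake, *Modular Forms*, Springer, 1989.

[N] Yu. V. Nesterenko, *Modular functions and transcendence questions*, Sb. Math. 187 (1996).

[P] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).

[S1] J.-P. Serre, *Abelian $\ell$-adic Representations and Elliptic Curves*, Benjamin, 1968.

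[S2] J.-P. Serre, *Sur les représentations modulaires de degré 2 de $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$*, Duke Math. J. 54 (1987).

[SD] H. P. F. Swinnerton-Dyer, *On $\ell$-adic representations and congruences for coefficients of modular forms*, in Lecture Notes in Math. 350 (1973).

[T] J. A. Thorne, *Towards the Fontaine–Mazur conjecture for $GL_2$*, arXiv:2608.07186.

[W] M. Waldschmidt, *Diophantine Approximation on Linear Algebraic Groups*, Springer, 2000.

[Z] D. Zagier, *Elliptic modular forms and their applications*, in *The 1-2-3 of Modular Forms*, Springer, 2008.
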